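\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\para}[1]{\medbreak\noindent{\bf #1}\ }
\newcommand{\pf}[2]{\para{#1.}({\it Proof of #2.})\ }
\newcommand{\done}{\hfill$\diamondsuit$}

\begin{document}

\title{On Three-Generator Satellite Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bleiler and Jones proved the meridional generator conjecture for satellite knots with a $(1,1)$ presentation. We show that the conjecture is false for satellite knots with a $(g,b)$ presentation, for every $g\ge3$ and every $b\ge1$. The source of the counterexamples is an explicit satellite of the trefoil whose group has rank three and whose tunnel number is three. We also construct hyperbolic knots in the $3$-sphere for which the Heegaard genus of the exterior exceeds the rank of the group by an arbitrarily large amount.
\end{abstract}

\maketitle

\section*{Introduction}

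We ask how far the generators of a knot group can be realized by the handles and bridges of a decomposition of the knot. A knot in $b$-bridge position with respect to a Heegaard surface of genus $g$ has a group generated by $g$ elements and $b$ meridians. The {\it meridional generator conjecture}, as formulated by S.~Bleiler and A.~Jones [BJ], asserts the converse. Its case $g=0$ is the problem of Cappell and Shaneson. Closely related is the {\it rank versus genus conjecture} for knots, which says that the rank of a knot group is the tunnel number plus one; see [O, Conjecture 3.9].

The main theorem of [BJ] classifies the satellite knots whose group is generated by one meridian and one other element. They are the tunnel number one satellites of Morimoto and Sakuma [MS], so both conjectures hold for them. M.~Boileau and R.~Weidmann [BW] went on to describe the two-generator $3$-manifolds with a non-trivial torus decomposition. For closed manifolds, rank can be smaller than Heegaard genus. There are Seifert fibred examples [BZ], graph manifold examples [We], [SW], and hyperbolic examples due to T.~Li [L2]. Li asked whether a knot in $S^3$, and in particular a prime knot, can have this property [L2, Question 2]. We know of no earlier example.

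We prove three theorems.

\smallbreak
\noindent $\cdot$ Theorem 3.1 gives an explicit satellite knot of rank three and tunnel number three. Thus the rank versus genus conjecture for knots fails in the first rank beyond that treated in [BJ] and [BW].

\smallbreak
\noindent $\cdot$ Theorem 4.1 gives, for each $g\ge3$, satellite knots whose groups are generated by $g$ elements and a single meridian, and whose genus $g$ bridge numbers are unbounded. Thus the meridional generator conjecture fails for all $g\ge3$ and all $b\ge1$.

\smallbreak
\noindent $\cdot$ Theorem 5.1 shows that any gap between genus and rank which occurs for a closed $3$-manifold is matched or exceeded by a hyperbolic knot in $S^3$. In particular the gap is unbounded for hyperbolic knots.

\smallbreak
We do not settle the cases $g\le2$. These include the problem of Cappell and Shaneson and the conjecture that two-generator knots have tunnel number one.

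Several ideas are borrowed. The way a generator is saved in 2.2 is the one behind Weidmann's closed graph manifolds of rank two and genus three [We]; see also [BW, Theorem 1]. Those manifolds contain Klein bottles, and our task is to make the saving inside $S^3$. Annulus sums, followed by a complicated gluing along the boundary, are used in [L2]. Bounding bridge numbers by twisting along an annulus of large tunnel number follows [BGL] and [PZ].

Sections 1 and 2 collect the topological and algebraic facts we need. Sections 3, 4 and 5 each state and prove one of the theorems.

\section{Topological Background}

\para{1.1.} All $3$-manifolds are compact and orientable. The exterior of a knot $K$ is $X_K$. The Dehn filling of $M$ along a slope $s$ is $M(s)$, and $\Delta(s,s')$ is the geometric intersection number of two slopes. For a curve $\delta\subset\partial M$, the manifold $M[\delta]$ is obtained by attaching a $2$-handle along $\delta$ and capping off any boundary spheres.

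Write $r(M)$ for the rank of $\pi_1(M)$. Write $h(M)$ for the {\it Heegaard genus}, that is, the least number of $1$-handles in a handle decomposition of $M$ with one $0$-handle. Then $r(M)\le h(M)$, and the tunnel number of $K$ is $h(X_K)-1$. Attaching $2$- and $3$-handles, and in particular Dehn filling, increases neither $r$ nor $h$. By Haken's lemma, $h$ is additive under connected sum; see [CG].

A Heegaard splitting is {\it weakly reducible} if its two sides contain disjoint essential discs, and {\it strongly irreducible} otherwise. A minimal genus splitting of an irreducible manifold is irreducible, and an irreducible splitting of genus two is strongly irreducible.

\para{1.2.} For $b\ge1$, a knot has a {\it $(g,b)$ decomposition} if it meets each handlebody of a genus $g$ Heegaard splitting of $S^3$ in $b$ trivial arcs [D]. The least such $b$ is the {\it genus $g$ bridge number} $b_g(K)$. Tubing along the arcs on one side shows that
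$$h(X_K)\le g+b_g(K).$$
A knot lying on a genus $g$ Heegaard surface has a $(g,1)$ decomposition, so it satisfies $h(X_K)\le g+1$.

A knot has a {\it $(g,b)$ presentation} if its group is generated by $g+b$ elements, $b$ of which are meridians. In [BJ] any simple closed curve on the boundary may serve in place of a meridian. Our examples use true meridians, so they are counterexamples under either reading.

\para{1.3. Theorem [KQ]; see also [BSS].} {\it Let $\Sigma$ be a strongly irreducible Heegaard surface of a closed irreducible manifold $M_1\cup_TM_2$, where $T$ is an incompressible torus. After an isotopy, every curve of $\Sigma\cap T$ is essential in both surfaces, and for some $i$ the surface $\Sigma\cap M_i$ is incompressible in $M_i$.}

\para{1.4.} Let $\mathcal K$ be the orientable circle bundle over the M\"obius band. It has a second Seifert fibration, over the disc with two exceptional fibres of order two. A regular fibre of the second fibration is the boundary of a M\"obius band section of the first.

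\para{1.5. Theorem [Ko].} {\it Let $Y=Y_1\cup_TY_2$, where $Y_i$ is Seifert fibred over the disc with two exceptional fibres and has regular fibre $f_i$. Suppose $\Delta(f_1,f_2)\ge2$. Then $h(Y)\ge3$, unless one piece is $\mathcal K$ and the other is the exterior of a two-bridge knot in $S^3$ whose meridian is glued to the circle bundle fibre of $\mathcal K$.}

\smallbreak
This is a special case of T.~Kobayashi's classification of the toroidal manifolds of genus two. In his other cases with a single separating torus, filling one piece along the regular fibre of the other gives a manifold of genus at most one. That forces $\Delta(f_1,f_2)=1$.

\para{1.6. Theorem [BW, Theorem 1].} {\it A closed irreducible $3$-manifold of rank two whose torus decomposition has at least three pieces has Heegaard genus two.}

\para{1.7. Theorem [L1].} {\it Let $M\subset S^3$ be irreducible, with connected incompressible boundary $F$ of positive genus. There is a bounded subset of the curve complex of $F$ (the Farey graph, if $F$ is a torus) such that every non-separating curve $\delta$ outside it satisfies
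$$h(M[\delta])=h(M).$$
If $F$ has genus at least two, the subset can be chosen so that in addition $M[\delta]$ is irreducible and $\partial$-irreducible, and every incompressible torus in $M[\delta]$ is boundary parallel or isotopic into $M$.}

\smallbreak
This is Li's amalgamation theorem for $M[\delta]=M\cup_FC$. Here $C$ is a solid torus or a compression body with one $2$-handle. Its homeomorphism type does not depend on $\delta$, and its compressing discs have boundary within distance one of $\delta$. The manifold $M$ is not a twisted $I$-bundle, as it lies in $S^3$. The genus formula is then [L1, Corollaries 1.6 and 1.8], and the irreducibility statements are [L1, Theorem 1.2]. That closed incompressible surfaces of bounded genus can be moved off $F$ is shown in the course of the proof; see [L1, Sections 1 and 6].

\para{1.8. Theorem [BGL].} {\it Let $R\subset S^3$ be an annulus whose boundary components $L_1$ and $L_2$ have non-zero linking number. Let $K^0$ be a knot meeting $R$ transversely in one interior point, and let $K^n$ be the result of twisting $K^0$ along $R$ a total of $n$ times. If $R$ lies in no genus $g$ Heegaard surface of $S^3$, then $b_g(K^n)\to\infty$ as $n\to\infty$.}

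\smallbreak
This is a case of [BGL, Corollary 1.3]. The pair $(R,K^0)$ is ``caught'' by [BGL, Lemma 2.5], because every Seifert surface for $L_1$ meets $L_2$. The corollary has one other alternative, an annulus in the exterior of $K^0\cup L_1\cup L_2$ joining a longitude of $L_1$ to a longitude of $L_2$. There is no such annulus here, because the linking numbers of $K^0$ with $L_1$ and $L_2$ have different parity.

\section{Algebraic Background}

\para{2.1.} The trefoil group is
$$B=\langle m_1,m_2\mid m_1m_2m_1=m_2m_1m_2\rangle .$$
The elements $m_1$ and $m_2$ are meridians, and the central element $z=(m_1m_2)^3$ is the regular fibre. The peripheral subgroup containing $m_1$ has basis $\{m_1,z\}$, and the Seifert longitude is $zm_1^{-6}$. Put
$$x=m_1z,\qquad \bar x=m_2z,\qquad v=x\bar x .$$
As $z$ is central, the defining relation gives $vxv^{-1}=\bar x$. The slope $x$ meets the meridian once, the fibre once, and the Seifert longitude seven times.

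\para{2.2. Lemma.} {\it Let a group $G$ be generated by $B$ and a subgroup $A$ containing $z$. Suppose that $A$ is generated by an element $y$ and a subgroup $H$ which contains both $x$ and $y^{-1}xy$. Then $G$ is generated by $H$ and the element $vy$.}

\pf{2.3}{2.2} Let $G'$ be the subgroup generated by $H$ and $vy$. It contains $x$ and
$$(vy)(y^{-1}xy)(vy)^{-1}=\bar x .$$
So it contains $v=x\bar x$, then $y$, and then all of $A$. In particular $z\in G'$. Hence $m_1=xz^{-1}$ and $m_2=\bar xz^{-1}$ lie in $G'$, and $G'=G$. \done

\para{2.4. Lemma.} {\it Let $\Gamma$ be obtained from a group $\Gamma_0$ by amalgamating free groups $F_1,\dots,F_N$ of rank two along infinite cyclic subgroups $\langle c_j\rangle=\Gamma_0\cap F_j$.

{\rm(a)} If $\Gamma_0$ is generated by $r$ elements together with one $\Gamma_0$-conjugate of each $c_j$, then $\Gamma$ has rank at most $r+2N$.

{\rm(b)} If $\Gamma_0$ contains no ${\bf Z}^2$ and no $c_j$ is a proper power in $F_j$, then $\Gamma$ contains no ${\bf Z}^2$.}

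\pf{2.5}{2.4} (a) Let the conjugates be $\gamma_jc_j\gamma_j^{-1}$. Take the $r$ elements together with a basis of each $\gamma_jF_j\gamma_j^{-1}$. The subgroup they generate contains $\Gamma_0$, hence each $\gamma_j$, hence each $F_j$.

(b) No vertex group contains ${\bf Z}^2$. So a subgroup ${\bf Z}^2$ would act by translations on a line in the Bass--Serre tree, and some non-trivial element would fix the line pointwise. The line contains two distinct edges at a vertex whose stabilizer is conjugate to some $F_j$. Their stabilizers intersect trivially, since the maximal cyclic subgroup $\langle c_j\rangle$ is malnormal in $F_j$. This is a contradiction. \done

\section{A Three-Generator Satellite Knot of Tunnel Number Three}

\para{3.1. Theorem.} {\it The satellite knot $K\subset S^3$ constructed in {\rm 3.2} has $r(X_K)=3$ and $h(X_K)=4$. That is, its group has rank three and its tunnel number is three.}

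\para{3.2.} Let $S$ be a Heegaard torus of $S^3$. The classes $(1,1)$, $(1,2)$ and $(2,3)$ meet pairwise once, so they are the three cycles of a theta graph in $S$ whose complement is a disc. Let $U$ be the $(1,1)$ cycle, which is unknotted, and let $\beta$ be the remaining edge. The arc $\beta$ joins the two sides of $U$ in $S$.

Lengthen $\beta$ slightly at both ends, and thicken it in the direction normal to $S$. The result is a disc $D$ which $U$ crosses twice, both times in the same direction. Put $k=\partial D$. Let $X_A$ be the exterior of the link $k\cup U$, and put $T_1=\partial N(U)$.

Let $\mu_U,\lambda_U$ be a meridian and Seifert longitude of $U$. Orient them so that the framing of $U$ given by $S$ is
$$\ell=\lambda_U+\mu_U .$$
Let $X_B$ be the trefoil exterior. In the notation of 2.1, glue $\partial X_B$ to $T_1$ by
$$\lambda_U=m_1,\qquad \mu_U=x .$$
Note that $z=\mu_U-\lambda_U$, so that
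$$\Delta(z,\ell)=2 .$$
The curve $\lambda_U$ bounds a meridian disc of the solid torus $X_U$, so $X_U\cup X_B=S^3$. Let $K$ be the image of $k$ in this sphere. It is a satellite of the trefoil with winding number two, and $X_K=X_A\cup_{T_1}X_B$.

\para{3.3. Proposition.} {\it We have $r(X_K)\le3$ and $h(X_K)\le4$.}

\pf{3.4}{3.3} Let $\Pi=D\cap X_A$, a twice punctured disc. Cutting $X_A$ along $\Pi$ gives the exterior $W$ of the graph $U\cup\beta$. Since $S-(U\cup\beta)$ is a disc, $W$ consists of two solid tori glued along a disc. So $W$ is a handlebody of genus two.

The handlebody $W$ meets $T_1$ in two annuli with core $\mu_U$. Take the basepoint in the first of them, and let $H$ be the image of $\pi_1(W)$ in $A=\pi_1(X_A)$. Let $y$ be a loop which runs in $T_1$ to the second annulus, crossing $\Pi$ once, and returns inside $W$. Since $y$ crosses $\Pi$ once, $H$ and $y$ generate $A$. The cores of the two annuli show that $x$ and $y^{-1}xy$ lie in $H$. By 2.2, the knot group is generated by $H$ and $vy$, and so by three elements.

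The space $X_A$ is obtained from $W$ by attaching $\Pi\times I$, which amounts to one $1$-handle and two $2$-handles. The trefoil has tunnel number one, so attaching $X_B$ requires just one more $1$-handle. Hence $h(X_K)\le4$. \done

\medbreak
The lower bounds come from a Dehn filling. Let $\lambda_k$ be the slope of $D$ on $\partial N(k)$, and put $Q=X_K(\lambda_k)$. Let $E$ be the exterior of the $(3,5)$ torus knot, and let $f$ be its regular fibre.

\para{3.5. Proposition.} {\it The group $H_1(Q)$ is finite, and
$$Q=X_B\cup_{T_1}P\cup_{T_2}E,$$
where $P$ is the orientable circle bundle over the projective plane with two holes. The fibre of $P$ is $x$ on $T_1$ and is the meridian of $E$ on $T_2$. Some section of $P$ has boundary slopes $\ell$ on $T_1$ and $f$ on $T_2$.}

\pf{3.6}{3.5} In $H_1(X_K)$ we have $\lambda_k=\pm2\mu_U$ and $\mu_U=7m_1$, while $m_1=\lambda_U$ is twice a generator. So $H_1(Q)$ has order $28$.

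In $X_A(\lambda_k)$ the surface $\Pi$ caps off to an annulus $\widehat\Pi$, whose boundary is two copies of $\mu_U$. Write $N(D)=D\times[-1,1]$, with $U$ meeting this ball in two vertical arcs. Cutting $X_A(\lambda_k)$ along $\widehat\Pi$ gives $W$ with a $2$-handle attached along $\partial D\times\{0\}$. This manifold is the subset $W\cup(D\times[-\frac12,\frac12])$ of $S^3$. It is therefore the exterior of the curve $U'$ obtained from $U$ by band surgery in $S$ along $\beta$. The two copies of $\widehat\Pi$ are meridional annuli on its boundary.

The curve $U'$ lies in $S$. It runs twice over $\beta$ and once over each of the other edges of the theta graph, so its class is $(1,2)+(2,3)=(3,5)$. Thus the cut open manifold is $E$.

Let $P$ be a regular neighborhood of $T_1\cup\widehat\Pi$ in $X_A(\lambda_k)$, so that its complement is a copy of $E$. The set $T_1\cup\widehat\Pi$ is fibred by circles parallel to $\mu_U$, over a circle with one chord. So $P$ is a circle bundle over a surface of Euler characteristic $-1$. This surface has two boundary components, corresponding to $T_1$ and $T_2=\partial E$. Hence it is the projective plane with two holes.

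Finally, push $U\cup\beta$ off $S$ to one side. This gives a section of $T_1\cup\widehat\Pi$, which extends to a section of $P$. Its boundary curves are $U$ and $U'$ pushed off $S$. These have slopes $\ell$ and $f$. \done

\para{3.7.} The fibres of adjacent pieces in 3.5 meet once. So $Q$ is irreducible and 3.5 is its torus decomposition. Any incompressible torus in $Q$ is isotopic to a vertical torus in one of the pieces. A two-sided essential curve in the base of $P$ is boundary parallel or bounds a M\"obius band. Hence an incompressible torus in $Q$ is isotopic to $T_1$, to $T_2$, or to a torus cutting off a copy of $\mathcal K$ from $P$. In the last case its other side has the form
$$X_B\cup P_0\cup E,$$
where $P_0$ is the product of a pair of pants with the fibre of $P$.

\para{3.8. Lemma.} {\it The manifolds $(X_B\cup P)(f)$, $(P\cup E)(z)$ and $X_B\cup P_0\cup E$ have Heegaard genus at least three. Consequently every incompressible torus in $Q$ has a side of Heegaard genus at least three.}

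\pf{3.9}{3.8} By 3.5, filling $T_2$ along $f$ turns $P$ into $\mathcal K$, with a M\"obius band section bounded by $\ell$. By 1.4, $\ell$ is the regular fibre of $\mathcal K$ over the disc. Now $\Delta(\ell,z)=2$, and the circle bundle fibre $x$ is not the meridian of the trefoil. So 1.5 applies to $(X_B\cup P)(f)$.

Next, twist the section of $P$ twice along a vertical annulus from $T_1$ to $T_2$, in the direction which changes $\ell$ to $\ell-2\mu_U=-z$. The new section meets $T_2$ in a slope $f'$ with $\Delta(f',f)=2$. So $P(z)$ is a copy of $\mathcal K$ whose regular fibre over the disc is $f'$. The $(3,5)$ torus knot is not two-bridge, so 1.5 applies to $(P\cup E)(z)$.

Lastly, fill the free boundary of $P_0$ along a slope meeting the fibre once. Then $P_0$ becomes $T^2\times I$, and we obtain a union $X_B\cup E$. Varying the slope changes the gluing by an arbitrary power of the Dehn twist along $x$. Since $z$ and $f$ each meet $x$ once, we can arrange that $\Delta(z,f)\ge2$. Neither piece is $\mathcal K$, so 1.5 applies again.

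Dehn filling does not increase genus, so the remaining assertions follow from 3.7. \done

\para{3.10. Lemma.} {\it Let $M\cup_TY$ be a closed manifold in which $T$ is an incompressible torus and $Y$ is a torus knot exterior with regular fibre $\phi$. Let $\Sigma$ be a Heegaard surface which meets $Y$ only in annuli with boundary essential in $T$. Then $\Sigma$ has genus at least $h(M(\phi))+1$.}

\pf{3.11}{3.10} If all the annuli were boundary parallel, a copy of $T$ would lie in a handlebody, which is impossible. So one of them is a cabling annulus. It cuts $Y$ into two solid tori whose cores are the exceptional fibres. Choose such an annulus $A_0$, and such a solid torus, so that the solid torus contains no other cabling annulus of $\Sigma\cap Y$. Let $\gamma$ be its core.

Any other component of $\Sigma$ in this solid torus is parallel into $T$. So we can shrink it to a solid torus $V_0$ with core $\gamma$ which meets $\Sigma$ only in an essential subannulus of $A_0$ on its boundary. Then $V_0$ lies in one handlebody $V_1$ of the splitting.

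The frontier of $V_0$ in $V_1$ is an incompressible annulus, so it is $\partial$-compressible in $V_1$. The $\partial$-compressing disc cannot lie in $V_0$, because the annulus winds at least twice around $\gamma$. The $\partial$-compression therefore produces a disc which cuts off from $V_1$ a solid torus with core $\gamma$. It follows that $\Sigma$ remains a Heegaard surface after any surgery on $\gamma$.

Perform the surgery along the regular fibre. It turns $Y$ into the connected sum of a solid torus with meridian $\phi$ and a lens space $L$. The order of $\pi_1(L)$ is the multiplicity of the other exceptional fibre, so $h(L)=1$. Thus $\Sigma$ is a Heegaard surface of $M(\phi)\,\#\,L$, and the lemma follows by additivity. \done

\para{3.12. Proposition.} {\it We have $h(Q)\ge4$.}

\pf{3.13}{3.12} Let $Q=V_1\cup_\Sigma V_2$ be a splitting of minimal genus, and suppose this genus is at most three. It is at least two, as $Q$ is toroidal. The two possibilities for $\Sigma$ are treated in turn.

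\para{3.13.1.} Suppose that $\Sigma$ is weakly reducible. By 1.1 it has genus three. Let $D_1\subset V_1$ and $D_2\subset V_2$ be disjoint essential discs. We may take both to be non-separating. Indeed, a separating disc can be replaced by a non-separating one on the side which misses the boundary of the other disc.

If $\partial D_1\cup\partial D_2$ separated $\Sigma$, then one side together with $D_1$ and $D_2$ would be a closed surface meeting a loop in $V_1$ exactly once. This surface is orientable, contradicting the finiteness of $H_1(Q)$. So compressing $\Sigma$ along both discs gives a single torus $T$. Each side of $T$ is a genus two handlebody with one $2$-handle attached, and so has Heegaard genus at most two. By 3.8, $T$ is compressible.

Thus one side of $T$ is the connected sum of a solid torus and a closed manifold $Y$, and $h(Y)\le1$ by additivity. Then $Q$ is the connected sum of $Y$ and a Dehn filling of the other side. As $Q$ is irreducible, it equals one of these summands. Hence $h(Q)\le2$, contradicting the minimality of $\Sigma$.

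\para{3.13.2.} Suppose that $\Sigma$ is strongly irreducible, and apply 1.3 to $T_2$. We use two standard facts. First, when $\Sigma$ is cut along essential curves, each piece has Euler characteristic at least $\chi(\Sigma)\ge-4$. Second, a connected two-sided incompressible surface with essential boundary in one of our Seifert pieces is a boundary parallel annulus, or is isotopic to a vertical or horizontal surface. In a torus knot exterior it is thus an annulus or the fibre Seifert surface.

Assume first that $\Sigma\cap E$ is incompressible in $E$. The Seifert surface of the $(3,5)$ torus knot has Euler characteristic $-7$, so $\Sigma\cap E$ consists of annuli. By 3.10 and 3.8, the genus of $\Sigma$ is at least $h((X_B\cup P)(f))+1\ge4$, a contradiction.

Assume instead that $\Sigma\cap(X_B\cup P)$ is incompressible in $X_B\cup P$. Isotope it, fixing its boundary, to meet $T_1$ minimally. The curves of $\Sigma\cap T_1$ are then essential in both surfaces, and $\Sigma\cap X_B$ and $\Sigma\cap P$ are incompressible. No component of $\Sigma\cap P$ is an annulus parallel into $T_1$.

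Suppose that $\Sigma\cap X_B$ contains a Seifert surface. The adjacent component of $\Sigma\cap P$ then has a boundary curve meeting the fibre $x$ seven times. It is therefore horizontal, and covers the base of $P$ with degree at least seven. Its Euler characteristic is at most $-7$, which is impossible.

So $\Sigma\cap X_B$ consists of annuli. By 3.10 and 3.8, the genus of $\Sigma$ is at least $h((P\cup E)(z))+1\ge4$. This is the final contradiction. \done

\pf{3.14}{3.1} By 3.3 and 3.12 we have $4\le h(Q)\le h(X_K)\le4$. The group of $Q$ is not cyclic, and its torus decomposition has three pieces. So 1.6 and 3.3 give $3\le r(Q)\le r(X_K)\le3$. \done

\section{The $(g,1)$ Presented Satellite Knots}

\para{4.1. Theorem.} {\it For each $g\ge3$ there are satellite knots $K^n\subset S^3$, each with a $(g,1)$ presentation, such that $b_g(K^n)\to\infty$.}

\smallbreak
Adding redundant meridians turns a $(g,1)$ presentation into a $(g,b)$ presentation, so we obtain the following.

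\para{4.2. Corollary.} {\it For every $g\ge3$ and $b\ge1$, infinitely many satellite knots have a $(g,b)$ presentation but no $(g,b)$ decomposition.}

\para{4.3.} Let $J$ be a non-trivial knot and let $s=q/p$ be a slope on $\partial N(J)$ with $p\ge2$. Write $J_s$ for the cable knot given by a curve of slope $s$.

\para{4.4. Lemma.} {\it The group of $J_s$ is generated by the group of $J$ and one meridian of $J_s$. For some such $s$ we have $h(X_{J_s})\ge h(X_J)+1$.}

\pf{4.5}{4.4} The cable space between $\partial N(J)$ and $\partial N(J_s)$ is Seifert fibred over an annulus with one cone point. The group of this orbifold is generated by its two boundary loops. The group of $\partial N(J)$ contains the fibre and a lift of the first loop. A meridian of $J_s$ meets the fibre once, so it is a lift of the second. This proves the first assertion.

The Farey graph has infinite diameter, and the slopes with $p\le1$ form a bounded set. So 1.7 provides a slope $s$ with $p\ge2$ and $h(X_J(s))=h(X_J)$. Surgery on $J_s$ along the cabling slope gives $X_J(s)\,\#\,L(p,q)$; see [G]. This manifold has genus $h(X_J)+1$. \done

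\pf{4.6}{4.1} Start with the knot of 3.1 and apply 4.4 a total of $g-3$ times. The result is a knot $J$ with
$$r(X_J)\le g,\qquad h(X_J)\ge g+1 .$$
One more application gives a curve $e$ of slope $q/p$ on $T=\partial N(J)$, with $p\ge2$ and $h(X_e)\ge g+2$.

In a collar $T\times[-1,1]$, let $R=e\times[-1,1]$. Its boundary components have linking number $\pm pq\ne0$. By 1.2 the knot $e$ lies on no genus $g$ Heegaard surface, so neither does $R$. Let $K^0$ be a curve in $T\times\{0\}$ meeting $e$ once. By 1.8, the knots $K^n$ obtained by twisting along $R$ satisfy $b_g(K^n)\to\infty$.

Each $K^n$ is a curve on $T$, of class $[K^0]\pm n[e]$. For large $n$ it winds at least twice around $J$, so it is a cable of $J$. By 4.4 its group is generated by $g$ elements and one meridian. \done

\section{Hyperbolic Knots}

\para{5.1. Theorem.} {\it For every closed connected orientable $3$-manifold $Z$ there is a hyperbolic knot $J\subset S^3$ with
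$$h(X_J)-r(X_J)\ge h(Z)-r(Z).$$}

Take for $Z$ the connected sum of $n$ copies of the manifold $Q$ of Section 3. It has genus $4n$ and rank at most $3n$. With 1.2 this gives the following.

\para{5.2. Corollary.} {\it For every $n$ there is a hyperbolic knot $J\subset S^3$ with $h(X_J)\ge r(X_J)+n$. If $g=r(X_J)$, then $J$ has a $(g,0)$ presentation and $b_g(J)\ge n$.}

\smallbreak
For $n\ge2$ such a knot does not even lie on a genus $g$ Heegaard surface. So the case $b=0$ of the meridional generator conjecture, which is singled out in [BJ, 1.3], is false as well.

\para{5.3.} We first describe a building block. Put the trefoil in one-bridge position with respect to a genus one splitting $S^3=V\cup V'$, with bridges $\alpha\subset V$ and $\alpha'\subset V'$. Let $c$ be the boundary of a meridian disc of $V'$ which misses a bridge disc for $\alpha'$. Then $c$ is a longitude of $V$.

Let $W_*$ be the exterior of $\alpha$ in $V$. It is a handlebody of genus two, and $W_*[c]$ is the trefoil exterior. The trefoil group is torsion free, so $c$ is not a proper power in $\pi_1(W_*)$. The trefoil group is also non-cyclic and freely indecomposable, so $c$ is not conjugate into a proper free factor. Hence every essential disc in $W_*$ meets $c$ at least twice.

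\para{5.4. Proposition.} {\it There is a submanifold $M\subset S^3$ such that

{\rm(a)} the closure of $S^3-M$ is a handlebody of genus at least two;

{\rm(b)} $h(M)\ge3$ and $h(M)-r(M)\ge h(Z)-r(Z)$;

{\rm(c)} $M$ is irreducible and $\partial$-irreducible, and contains no incompressible torus.}

\pf{5.5}{5.4} Present $Z$ as surgery on a link $L_1\cup\dots\cup L_d\subset S^3$ with $d\ge2$. In the link exterior choose disjoint arcs joining $\partial N(L_i)$ to $\partial N(L_{i+1})$ for $1\le i<d$, and drill them out to obtain a manifold $M_0$. By a theorem of R.~Myers [My], the arcs can be chosen so that $M_0$ is irreducible, $\partial$-irreducible and atoroidal. Its boundary is connected of genus $d$, so $\pi_1(M_0)$ contains no ${\bf Z}^2$. Its complement in $S^3$ is a handlebody.

Let $s_1,\dots,s_d\subset\partial M_0$ be the surgery curves. Since the arcs join the components in a tree, attaching $2$-handles along the $s_i$ gives $Z$ with a ball removed. Thus $\pi_1(M_0)$ is generated by $r(Z)$ elements together with all conjugates of the $s_i$. As the group is finitely generated, finitely many conjugates suffice. Let these be conjugates of $c_1,\dots,c_N$, where each $c_j$ is one of the $s_i$. We may assume that every $s_i$ occurs, so $N\ge2$.

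Choose disjoint annuli $A_1,\dots,A_N$ in $\partial M_0$, with the core of $A_j$ parallel to $c_j$. Attach a copy $W_j$ of $W_*$ to each $A_j$, along an annular neighborhood of $c$. Call the result $M$.

\para{5.5.1.} Since $c$ is a longitude of $V$, attaching copies of $V$ in the same way only thickens $M_0$ along the annuli. This can be done inside $S^3$, and the complement is still a handlebody. Drilling out the $N$ copies of $\alpha$ gives $M$, and adds $N$ one-handles to the complement. This proves (a).

\para{5.5.2.} By 2.4(a) we have $r(M)\le r(Z)+2N$.

Attach a $2$-handle to $M$ along each boundary circle of each $A_j$, and cap off all boundary spheres. Each $A_j$ extends to a separating sphere. Cut along these spheres and cap them off. Then $M_0$ becomes $Z$, and each $W_j$ becomes the trefoil exterior $W_*[c]$, which has genus two. By 1.1,
$$h(M)\ge h(Z)+2N .$$
This proves (b).

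\para{5.5.3.} A submanifold of $S^3$ with connected complement is irreducible. By 5.3 and 2.4(b), $\pi_1(M)$ contains no ${\bf Z}^2$, so $M$ contains no incompressible torus.

Suppose that $\partial M$ is compressible. Choose a compressing disc meeting the incompressible annuli $A_j$ minimally. It meets them only in spanning arcs. If there are any, an outermost one cuts off a disc in $M_0$ or in some $W_j$ which meets the core of an annulus once. If there are none, the disc itself lies in $M_0$ or in some $W_j$ and misses the annuli. It is essential there, since a disc in the boundary of that piece cannot contain one of the annuli. Both possibilities are excluded, in $M_0$ by $\partial$-irreducibility and in $W_j$ by 5.3. This proves (c). \done

\pf{5.6}{5.1} Let $M$ be as in 5.4. Some pseudo-Anosov map of $\partial M$ extends over the complementary handlebody [FL], and pseudo-Anosov maps have unbounded orbits in the curve complex [MM]. So the handlebody has a non-separating disc whose boundary $\delta$ lies outside the bounded set of 1.7.

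Adding a neighborhood of this disc to $M$ embeds $M[\delta]$ in $S^3$. The complement is a handlebody of genus one less. By 1.7, $M[\delta]$ is irreducible and $\partial$-irreducible, its incompressible tori are all boundary parallel, and
$$h(M[\delta])=h(M),\qquad r(M[\delta])\le r(M).$$
If the complement still has genus at least two, then $M[\delta]$ again satisfies (a), (b) and (c), and we repeat the step.

The process ends with the exterior of a non-trivial knot $J$ which is not a satellite, and which has $h(X_J)=h(M)$ and $r(X_J)\le r(M)$. As $h(X_J)\ge3$, the knot is not a torus knot. By Thurston's theorem [T] it is hyperbolic, and the required inequality follows from 5.4(b). \done

\begin{thebibliography}{BGL}

\bibitem[BSS]{BSS} D. Bachman, S. Schleimer and E. Sedgwick, {\it Sweepouts of amalgamated $3$-manifolds}, Algebr. Geom. Topol. 6 (2006).

\bibitem[BGL]{BGL} K. Baker, C. Gordon and J. Luecke, {\it Bridge number and integral Dehn surgery}, Algebr. Geom. Topol. 16 (2016). Numbering as in arXiv:1303.7018.

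\bibitem[BJ]{BJ} S. Bleiler and A. Jones, {\it On two-generator satellite knots}, arXiv:math/9703206.

\bibitem[BW]{BW} M. Boileau and R. Weidmann, {\it The structure of $3$-manifolds with two-generated fundamental group}, Topology 44 (2005). Numbering as in arXiv:math/0111327.

\bibitem[BZ]{BZ} M. Boileau and H. Zieschang, {\it Heegaard genus of closed orientable Seifert $3$-manifolds}, Invent. Math. 76 (1984).

\bibitem[CG]{CG} A. Casson and C. Gordon, {\it Reducing Heegaard splittings}, Topology Appl. 27 (1987).

\bibitem[D]{D} H. Doll, {\it A generalized bridge number for links in $3$-manifolds}, Math. Ann. 294 (1992).

\bibitem[FL]{FL} A. Fathi and F. Laudenbach, {\it Diff\'eomorphismes pseudo-Anosov et d\'ecomposition de Heegaard}, C. R. Acad. Sci. Paris 291 (1980).

\bibitem[G]{G} C. Gordon, {\it Dehn surgery and satellite knots}, Trans. Amer. Math. Soc. 275 (1983).

\bibitem[Ko]{Ko} T. Kobayashi, {\it Structures of the Haken manifolds with Heegaard splittings of genus two}, Osaka J. Math. 21 (1984).

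\bibitem[KQ]{KQ} T. Kobayashi and R. Qiu, {\it The amalgamation of high distance Heegaard splittings is always efficient}, Math. Ann. 341 (2008).

\bibitem[L1]{L1} T. Li, {\it Heegaard surfaces and the distance of amalgamation}, Geom. Topol. 14 (2010). Numbering as in arXiv:0807.2869.

\bibitem[L2]{L2} T. Li, {\it Rank and genus of $3$-manifolds}, J. Amer. Math. Soc. 26 (2013).

\bibitem[MM]{MM} H. Masur and Y. Minsky, {\it Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MS]{MS} K. Morimoto and M. Sakuma, {\it On unknotting tunnels for knots}, Math. Ann. 289 (1991).

\bibitem[My]{My} R. Myers, {\it Excellent $1$-manifolds in compact $3$-manifolds}, Topology Appl. 49 (1993).

\bibitem[O]{O} M. Ozawa, {\it Knots and surfaces}, arXiv:1603.09039.

\bibitem[PZ]{PZ} J. Purcell and A. Zupan, {\it Independence of volume and genus $g$ bridge numbers}, arXiv:1512.03869.

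\bibitem[SW]{SW} J. Schultens and R. Weidmann, {\it On the geometric and the algebraic rank of graph manifolds}, Pacific J. Math. 231 (2007).

\bibitem[T]{T} W. Thurston, {\it Three dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982).

\bibitem[We]{We} R. Weidmann, {\it Some $3$-manifolds with $2$-generated fundamental group}, Arch. Math. 81 (2003).

\end{thebibliography}

\end{document}
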